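\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cJ}{\mathcal{J}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Sharp van der Corput estimates for mixed derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound oscillatory integrals under the sole hypothesis that one mixed derivative of the phase is large. If $|\partial_x^j\partial_y^ku|\ge\la$ on the unit square, with $j\neq2$ and $k\ge4(j+1)^2$, we show that the integral of $e^{iu}$ is at most $C_{j,k}\la^{-1/(j+k)}$, which is sharp. Up to a factor $\la^\ep$, we also find the sharp decay for $\partial_x\partial_y^k$ when $k\ge3$, and for $\partial_x^2\partial_y^k$ and $\partial_{x_1}\partial_{x_2}\partial_y^k$ when $k\ge18$. In each dimension we replace the exponentially small exponents given by the method of Carbery, Christ and Wright with polynomially small ones.
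\end{abstract}
\maketitle

\section{Oscillatory integral estimates}

Van der Corput's lemma asks nothing of the phase except a lower bound on one derivative. Its constant was determined asymptotically by K. Rogers \cite{ro}. In several variables even the exponent is in question. A. Carbery, M. Christ and J. Wright \cite{ca} proved that if some entry of the multi-index $\beta$ is at least two, and $|\partial^\beta u|\ge\la$ on the unit cube, then
$$
\left|\int_{[0,1]^n}e^{iu}\right|\le C_\beta\la^{-c}
$$
for some $c=c(\beta)>0$. They also showed that there is no such estimate when $\beta=(1,1)$. The best exponent was left open; see also \cite{cw}. For $\beta=(j,k)$, their method of repeated differencing gives $c=1/(2^jk)$, whereas the one-dimensional lemma suggests $1/(j+k)$. We prove the following in Section~\ref{vdc}. All phases are real and smooth, but no constant depends on their smoothness.

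\begin{thm}\label{main}
Let $j=1$ with $k=4$ or $k\ge6$, or let $j\ge3$ with $k\ge4(j+1)^2$. Suppose that $|\partial_x^j\partial_y^ku|\ge\la>0$ on $[0,1]^2$. Then
$$
\left|\int_0^1\int_0^1e^{iu(x,y)}\,dx\,dy\right|\le\frac{C_{j,k}}{\la^{1/(j+k)}}.
$$
\end{thm}

If we allow a factor $\la^\ep$, we can treat every multi-index with an entry at least two. Variables that are not differentiated may be integrated trivially, so we omit them.

\begin{thm}\label{gen}
Let $\beta=(\alpha_1,\ldots,\alpha_m,k)$, where $m\ge1$, each $\alpha_l\ge1$ and $k\ge2$. Let $M$ be the least positive integer with $M(M-1)\ge k-1$, and set
$$
B=2^m\alpha_1\cdots\alpha_m,\qquad \Gamma=\max\{k+B/2,\,BM\}.
$$
Suppose that $|\partial^\beta u|\ge\la\ge1$ on $[0,1]^{m+1}$. Then, for all $\ep>0$,
$$
\left|\int_{[0,1]^{m+1}}e^{iu}\right|\le C_{\beta,\ep}\,\la^{-1/\Gamma+\ep}.
$$
\end{thm}

\noindent Since $M<\sqrt k+3/2$, in the plane we have $\Gamma\le\max\{j+k,\,j(2\sqrt k+3)\}$. We have $\Gamma=|\beta|$ for $\beta=(1,k)$ with $k=3$ or $k\ge5$, for $\beta=(2,k)$ and $\beta=(1,1,k)$ with $k\ge18$, and for $\beta=(j,k)$ with $k\ge4(j+1)^2$. In any dimension, $\Gamma-|\beta|$ stays bounded as $k\to\infty$ with the other entries fixed.

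The exponent $1/|\beta|$ cannot be exceeded. Indeed, for
$$
u(x)=\la(x_1+\dots+x_n-n/2)^{|\beta|}/|\beta|!
$$
the integral is asymptotic to a non-zero multiple of $\la^{-1/|\beta|}$. This decay is well known if the constant may depend on higher derivatives of the phase \cite[Chapter~VIII]{st}. There are also sharp estimates for analytic phases, with constants depending on the phase \cite{ps}, and for polynomials, with constants depending on the degree \cite{ca}, \cite{pss}. We know of no earlier case of a mixed derivative for which the best exponent for the oscillatory integral was found without further hypotheses.

The obstacle is that any function $\sum_{l<j}x^lf_l(y)+\sum_{l<k}y^lg_l(x)$ may be added to $u$, so that we cannot integrate by parts in either variable. We will remove all $j$ derivatives in $x$ at once, by comparing $j$-tuples of points with equal power sums, and then exploit the cancellation in $y$ on several intervals simultaneously.

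We write $a\lesssim b$ for $a\le Cb$, where $C$ may depend on $\beta$ and on fixed parameters such as $\ep$, but never on the phase or on $\la$.

\section{Divided differences}

For distinct nodes $y_1,\ldots,y_k$, the divided difference of a smooth real function $f$ satisfies
\begin{equation}\label{dd}
f[y_1,\ldots,y_k]=\sum_{l=1}^kf(y_l)\prod_{l':l'\neq l}(y_l-y_{l'})^{-1}=\frac{f^{(k-1)}(\zeta)}{(k-1)!}
\end{equation}
for some $\zeta$ in their convex hull; see \cite{ik} or \cite{ro}. In \cite{ro}, van der Corput's lemma is deduced by placing the nodes in a sublevel set of the derivative of the phase. We follow that argument, but share the nodes among several intervals.

Let $\sigma(k,M)$ be the minimum of $\sum_{l=1}^M1/N_l$ over positive integers $N_l$ with $\sum_{l=1}^MN_l\le k-1+M$. Then $\sigma(4,2)=5/6$, and by the Cauchy--Schwarz inequality,
$$
\sigma(k,M)\ge\frac{M^2}{k-1+M}.
$$
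In particular $\sigma(k,2)\ge4/(k+1)$, and $\sigma(k,M)\ge1$ when $M(M-1)\ge k-1$.

\begin{lem}\label{several}
Suppose that $k\ge2$ and $|U^{(k)}|\ge\La>0$ on an interval of length $r$. Let $I_1,\ldots,I_M$ be subintervals at distance at least $\eta r$ from one another. Then, for $0<\sigma\le\sigma(k,M)$,
$$
\prod_{l=1}^M\left|\frac1r\int_{I_l}e^{iU}\right|\le C_{k,M,\eta}(\La r^k)^{-\sigma}.
$$
\end{lem}

\begin{proof}
We rescale so that $r=1$, and we may suppose that each $d_l=|\int_{I_l}e^{iU}|$ is positive. The part of $I_l$ where $|U'|>8k/d_l$ consists of at most $2(k-1)$ intervals on which $U'$ is monotone. By the first derivative test, whose constant is $2$ (see \cite{ro}), each contributes at most $d_l/(4k)$ to the integral. Hence
$$
E_l=\{y\in I_l:|U'(y)|\le8k/d_l\}
$$
has measure at least $d_l/2$.

Let $n_1,\ldots,n_M$ be non-negative integers with sum $k$. We choose $n_l$ points in $E_l$, at distance at least $d_l/(4k)$ from one another, and apply (\ref{dd}) to $U'$ with these $k$ nodes. A node in $E_l$ contributes $O(d_l^{-n_l})$ to the sum. Thus there is a $c>0$ such that $L=c\La$ satisfies
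\begin{equation}\label{share}
L\le\max_ld_l^{-n_l}
\end{equation}
for every such choice of $n_1,\ldots,n_M$.

As $d_l\le1$, we may suppose that $L>1$. Let $N_l$ be the least positive integer with $d_l^{-N_l}\ge L$, which exists by (\ref{share}) with $n_l=k$. If $\sum(N_l-1)\ge k$, we could take $n_l\le N_l-1$ for all $l$, contrary to (\ref{share}). Hence $\sum N_l\le k-1+M$, and
$$
\prod_ld_l\le L^{-\sum1/N_l}\le L^{-\sigma}.\qedhere
$$
\end{proof}

\section{A mean value theorem for sums}

Let $x_1<\dots<x_j$ and $x_1'<\dots<x_j'$ be points of $[0,1]$. We call the functional
$$
\nu w=\sum_{l=1}^jw(x_l')-\sum_{l=1}^jw(x_l)
$$
a \emph{balanced difference} of order $j$ if it annihilates all polynomials of degree less than $j$. We write $|\nu|$ for the absolute value of $\nu(x^j/j!)$.

A balanced difference has coefficients $\pm1$, so it can arise from expanding a power of an oscillatory integral. It involves $2j$ points, where an iterated difference involves $2^j$. The next lemma shows that it still detects the $j$th derivative. The calculation is the classical one for differentiating with respect to an elementary symmetric function, and we claim no novelty for it.

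\begin{lem}\label{mvt}
Suppose that $\nu$ is a balanced difference of order $j$ and that $w:[0,1]\to\mathbb{R}$ is smooth. Then there exists $\zeta\in[0,1]$ such that
$$
|\nu w|=|\nu|\,|w^{(j)}(\zeta)|.
$$
\end{lem}

\begin{proof}
Let $P(z)=\prod(z-x_l)$. By Newton's identities, $\prod(z-x_l')=P(z)-c$ for some constant $c$. The polynomial $P-\tau$ has $j$ distinct real roots precisely when $\tau$ is greater than every local minimum value of $P$ and less than every local maximum value. This holds for $\tau=0$ and $\tau=c$, and so for all $\tau$ in between. The roots $x_1(\tau)<\dots<x_j(\tau)$ satisfy
$$
\frac{dx_l}{d\tau}=\prod_{l':l'\neq l}(x_l(\tau)-x_{l'}(\tau))^{-1}.
$$
In particular they are monotone, and remain in $[0,1]$. By (\ref{dd}) and the intermediate value theorem,
$$
\nu w=\int_0^cw'[x_1(\tau),\ldots,x_j(\tau)]\,d\tau=\frac{c}{(j-1)!}\,w^{(j)}(\zeta)
$$
for some $\zeta\in[0,1]$. Taking $w(x)=x^j/j!$ shows that $|c|/(j-1)!=|\nu|$.
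\end{proof}

Suppose that $|\partial^\beta u|\ge\la$, where $\beta=(\alpha_1,\ldots,\alpha_m,k)$, and let $\nu_l$ be a balanced difference of order $\alpha_l$ acting in the variable $x_l$. Applying the lemma in each variable in turn, we see that the function $U=\nu_1\cdots\nu_mu$ of the last variable satisfies
\begin{equation}\label{lower}
|U^{(k)}|\ge\la|\nu_1|\cdots|\nu_m|.
\end{equation}

\section{Mean square estimates}

We first show that a large integral receives contributions from several separated intervals at some scale. This is a one-dimensional form of the two-ends reduction of T. Wolff \cite{wo} and of the decomposition of J. Bourgain and L. Guth \cite{bg}.

Given $M\ge1$ and $0<\ep\le1$, we fix a power of two $K$ with $K^{\ep/4}\ge4M$. An \emph{$M$-family} consists of a dyadic interval $I\subset[0,1]$, called the parent, and $M$ pairwise non-adjacent dyadic subintervals $I_1,\ldots,I_M$ of length $|I|/K$, called the members. There are $O(1/r)$ families whose parent has length $r$.

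\begin{lem}\label{broad}
Suppose that $\|h\|_{L^2[0,1]}\le1$ and $|\int_0^1h|\ge\rho>0$. Then there is an $M$-family with $|I|\ge\rho^4$ and
$$
\left|\int_{I_l}h\right|\ge\frac{\rho^{1+\ep}}{2K},\qquad l=1,\ldots,M.
$$
\end{lem}

\begin{proof}
As $|\int_Ih|\le|I|^{1/2}$, there is a dyadic interval $I$ which maximises $|I|^{-\ep/4}|\int_Ih|$. With $S=|\int_Ih|$ we have $|I|^{\ep/4}\rho\le S\le|I|^{1/2}$, so that $|I|\ge\rho^4$ and $S\ge\rho^{1+\ep}$.

We divide $I$ into $K$ equal intervals. By maximality, the integral over each has modulus at most $K^{-\ep/4}S$. Those for which it is less than $S/(2K)$ contribute at most $S/2$ in all. Hence there are at least $K^{\ep/4}/2\ge2M$ others, and among these we choose $M$ that are pairwise non-adjacent.
\end{proof}

Next we bound a power of an integral in terms of balanced differences. The change of variables to power sums is familiar from Fourier restriction to curves; see for example \cite{ch}.

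\begin{lem}\label{point}
Let $j\ge1$ and $0<\ep\le1$. For each $j$-family $\cJ$, with parent $J$, there is a set $Z_\cJ$ of points $z=(s,t,t')\in[0,j]^{j-1}\times[0,1]^2$, and there are balanced differences $\nu_z$ of order $j$ with $|\nu_z|=|J|^j|t-t'|$, such that the following holds. If $\|g\|_{L^2[0,1]}=1$, then there are functions $H_\cJ$ on $Z_\cJ$ satisfying
\begin{equation}\label{hbound}
\|H_\cJ\|_2+\int_{Z_\cJ}\frac{|H_\cJ(z)|}{|t-t'|^{\sigma}}\,dz\lesssim\int_J|g|^2
\end{equation}
for each fixed $0<\sigma<1$, and
\begin{equation}\label{pointwise}
\left|\int_0^1ge^{iw}\right|^{2j}\lesssim\La^{-2}+\La^{2j\ep}\sum_{\cJ:|J|\ge\La^{-4}}|J|^j\int_{Z_\cJ}H_\cJ(z)e^{i\nu_zw}\,dz
\end{equation}
for all real $w$ and all $\La\ge1$. Each term of the sum is non-negative.
\end{lem}

\begin{proof}
If $|\int ge^{iw}|\le1/\La$, then its $2j$th power is at most $\La^{-2}$. Otherwise we apply Lemma~\ref{broad}. In either case,
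$$
\left|\int_0^1ge^{iw}\right|^{2j}\lesssim\La^{-2}+\La^{2j\ep}\sum_{\cJ:|J|\ge\La^{-4}}\left|\prod_{l=1}^j\int_{J_l}ge^{iw}\right|^2.
$$

We fix $\cJ$, with its members in increasing order, and let $\phi:[0,1]\to J$ be the increasing affine bijection. On $\prod_l\phi^{-1}(J_l)$ we use the coordinates
$$
s=\Big(\sum_l\xi_l,\ \ldots,\ \sum_l\xi_l^{j-1}\Big),\qquad t=\frac1{j!}\sum_l\xi_l^j,
$$
where $s$ is absent if $j=1$. This map is injective by Newton's identities. Its Jacobian is the Vandermonde determinant $V$, which is comparable to $1$ because the members are separated. Set
$$
G(s,t)=\frac{|J|^{j/2}}{V}\prod_lg(\phi(\xi_l)),\qquad W(s,t)=\sum_lw(\phi(\xi_l)),
$$
with $G=0$ off the image, and write $G_s=G(s,\cdot)$. Then
$$
\prod_l\int_{J_l}ge^{iw}=|J|^{j/2}\iint Ge^{iW}\,dt\,ds,\qquad
\|G\|_2^2\lesssim\Big(\int_J|g|^2\Big)^j\le\int_J|g|^2.
$$
Since $\int\|G_s\|_2\,ds\lesssim\|G\|_2$, the Cauchy--Schwarz inequality gives
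$$
\left|\iint Ge^{iW}\,dt\,ds\right|^2\lesssim\int\frac{\|G\|_2}{\|G_s\|_2}\left|\int G(s,t)e^{iW(s,t)}\,dt\right|^2ds,
$$
where we omit those $s$ with $\|G_s\|_2=0$.

Let $Z_\cJ$ be the set of $(s,t,t')$ for which $(s,t)$ and $(s,t')$ both lie in the image, and define
$$
\nu_zw=W(s,t)-W(s,t'),\qquad H_\cJ(z)=\frac{\|G\|_2}{\|G_s\|_2}\,G(s,t)\overline{G(s,t')}.
$$
Then $\nu_z$ is a balanced difference with $|\nu_z|=|J|^j|t-t'|$, and expanding the square gives (\ref{pointwise}). Finally $\|H_\cJ\|_2=\|G\|_2^2$, and by Young's inequality in $t$ and $t'$, the integral in (\ref{hbound}) is $\lesssim\|G\|_2\int\|G_s\|_2\,ds\lesssim\|G\|_2^2$.
\end{proof}

We can now pass from balanced differences of a phase to the phase itself. Below, $\E$ denotes integration in $\omega$ over a probability space.

\begin{thm}\label{square}
Let $\Phi(x,\omega)$ be real, where $x\in[0,1]^m$, and let $\La>0$ and $0<\sigma<\sigma_0\le1$. Suppose that
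$$
|\E\,e^{i\nu_1\cdots\nu_m\Phi}|\le(\La|\nu_1|\cdots|\nu_m|)^{-\sigma_0}
$$
whenever each $\nu_l$ is a balanced difference of order $\alpha_l$ in the variable $x_l$. Then, with $B=2^m\alpha_1\cdots\alpha_m$,
\begin{equation}\label{ltwo}
\|\E\,e^{i\Phi}\|_{L^2([0,1]^m)}\lesssim\La^{-\sigma/B}.
\end{equation}
Furthermore, if $m=1$ and $\|g\|_2=1$, then
\begin{equation}\label{moment}
\E\left|\int_0^1g(x)e^{i\Phi(x,\omega)}\,dx\right|^{2\alpha_1}\lesssim\La^{-\sigma}.
\end{equation}
\end{thm}

\begin{proof}
Both left-hand sides are at most $1$, so we suppose that $\La\ge2$. Write $j=\alpha_1$. As $\sigma<\sigma_0$ is arbitrary, it is enough to prove the estimates with an extra factor $\La^{2j\ep}\log\La$ for every $\ep>0$.

When $m=1$, we apply (\ref{pointwise}) with $w=\Phi(\cdot,\omega)$ and integrate in $\omega$. By the hypothesis and (\ref{hbound}), the term corresponding to $\cJ$ is
$$
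\lesssim|J|^j(\La|J|^j)^{-\sigma}\int_J|g|^2\le\La^{-\sigma}\int_J|g|^2.
$$
Each of the $O(\log\La)$ values of $|J|$ therefore contributes $O(\La^{-\sigma})$. This proves (\ref{moment}), and (\ref{ltwo}) follows by H\"older's inequality and duality.

When $m\ge2$ we use induction. Write $x=(x_1,x')$ and $B=2jB'$, so that $B'\ge2$. Let $\|g\|_{L^2([0,1]^m)}=1$, and write $g(x_1,x')=b(x')g_{x'}(x_1)$, where $b\ge0$ and $\|g_{x'}\|_2=1$. Since $\int b\le\|b\|_2=1$, we have
$$
\left|\int g\,\E\,e^{i\Phi}\,dx\right|^{2j}\le\int b(x')\,\E\left|\int_0^1g_{x'}e^{i\Phi}\,dx_1\right|^{2j}dx'.
$$
We apply (\ref{pointwise}) to each $g_{x'}$, and denote the resulting functions by $H_{\cJ,x'}$. The term corresponding to $\cJ$ becomes
$$
|J|^j\int_{Z_\cJ}\int b(x')H_{\cJ,x'}(z)\,\E\,e^{i\nu_z\Phi}\,dx'\,dz.
$$

The phase $\nu_z\Phi$ satisfies the hypothesis in the variables $x'$, with $\La|\nu_z|$ in place of $\La$. As $2\sigma/B'<1$, the inductive hypothesis gives
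$$
\int_{Z_\cJ}\int|\E\,e^{i\nu_z\Phi}|^2\,dx'\,dz\lesssim\int_{Z_\cJ}(\La|J|^j|t-t'|)^{-2\sigma/B'}dz\lesssim(\La|J|^j)^{-2\sigma/B'}.
$$
By (\ref{hbound}) we also have $\|H_{\cJ,x'}\|_2^2\lesssim\int_J|g_{x'}|^2$. Hence, by the Cauchy--Schwarz inequality, the term is
$$
\lesssim\La^{-\sigma/B'}|J|^{j(1-\sigma/B')}\Big(\int_{x_1\in J}|g|^2\Big)^{1/2}\le\La^{-\sigma/B'}\Big(|J|\int_{x_1\in J}|g|^2\Big)^{1/2}.
$$
Each value of $|J|$ contributes $O(\La^{-\sigma/B'})$, by the Cauchy--Schwarz inequality once more. Taking $2j$th roots and using duality, we obtain (\ref{ltwo}).
\end{proof}

\section{Van der Corput lemmas}\label{vdc}

We write points of $[0,1]^{m+1}$ as $(x,y)$ with $y\in[0,1]$, and set
$$
T_I(x)=\int_Ie^{iu(x,y)}\,dy,\qquad X_\rho=\{x\in[0,1]^m:|T_{[0,1]}(x)|\ge\rho\}.
$$
The integral that we wish to estimate is at most $\int_0^1|X_\rho|\,d\rho$.

Suppose that the intervals $I_1,\ldots,I_N\subset[0,1]$, which need not be distinct, and the number $\kappa>0$ satisfy
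\begin{equation}\label{kappa}
\prod_{l=1}^N\left|\frac1{|I_l|}\int_{I_l}e^{iU}\right|\lesssim\frac1{\kappa\La}\qquad\text{whenever }|U^{(k)}|\ge\La\text{ on }[0,1].
\end{equation}
Let $\omega=(y_1,\ldots,y_N)$ be uniformly distributed on $I_1\times\dots\times I_N$, and let $\Phi(x,\omega)=\sum_lu(x,y_l)$. By (\ref{lower}) and Theorem~\ref{square},
\begin{equation}\label{product}
\int_{[0,1]^m}\prod_{l=1}^N\frac{|T_{I_l}(x)|^2}{|I_l|^2}\,dx\lesssim(\la\kappa)^{-2\sigma/B}
\end{equation}
for each $0<\sigma<1$. If $M(M-1)\ge k-1$, then by Lemma~\ref{several} the members of an $M$-family with parent $I$ satisfy (\ref{kappa}) with $\kappa=|I|^k$.

\begin{proof}[Proof of Theorem \ref{gen}]
We suppose that $\la\ge2$, and set
$$
p=2\Gamma/B=\max\{1+2k/B,\,2M\}.
$$
Let $1/\la\le\rho\le1$ and $\tau=\rho^{1+\ep}/(2K)$. By Lemma~\ref{broad}, for each $x\in X_\rho$ there is an $M$-family such that $|T_{I_l}(x)|\ge\tau$ for all $l$. Its parent has length $r\ge\tau$. By (\ref{product}), the set of $x$ for which a given family has this property has measure
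$$
\lesssim\la^\ep(r/\tau)^{2M}(\la r^k)^{-2/B}.
$$
There are $O(1/r)$ families for each $r$, and $r^{-1-2k/B}(r/\tau)^{2M}\le\tau^{-p}$. Summing over the $O(\log\la)$ values of $r$, we find that
$$
|X_\rho|\lesssim\la^{C\ep}\la^{-2/B}\rho^{-p},
$$
where $C$ depends only on $\beta$. We use this for $\rho\ge\la^{-1/\Gamma}$, and $|X_\rho|\le1$ otherwise. Integrating in $\rho$ gives the bound $\la^{-1/\Gamma+C\ep}$.
\end{proof}

From now on we work in the plane, with $|\partial_x^j\partial_y^ku|\ge\la$. In order to remove the factor $\la^\ep$, we must avoid summing over all scales in either variable. The next lemma deals with the $x$ variable, by interchanging the roles of $x$ and $y$. We decompose away from the diagonal as in the work of T. Tao, A. Vargas and L. Vega \cite{tvv}.

\begin{lem}\label{local}
Let $j\ge3$, let $I\subset[0,1]$ be an interval, and set $a=(\la|I|^k)^{-1/j}$. Suppose that $|T_I|\ge\theta|I|>0$ on a set $X\subset[0,1]$ of positive measure. Then there is an interval $J\subset[0,1]$ such that
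$$
|J|\lesssim\theta^{-8k}a^5|X|^{-4}\qquad\text{and}\qquad|X\cap J|\ge\theta^2|X|/6.
$$
\end{lem}

\begin{proof}
We rescale in $y$, so that $I=[0,1]$ and $|\partial_x^j\partial_y^ku|\ge a^{-j}$. Let $g=\overline{T_I}/|T_I|$ on $X$, and write
$$
S_J(y)=\int_{X\cap J}g(x)e^{iu(x,y)}\,dx.
$$
For dyadic intervals of equal length, we write $J\sim J'$ if they are not adjacent but the dyadic intervals of twice the length containing them are adjacent. Let $R_0\le1$ be a power of two. Every pair $(x,x')$ lies either in equal or adjacent dyadic intervals of length $R_0$, or in exactly one $J\times J'$ with $J\sim J'$ and $|J|\ge R_0$, apart from a null set. Hence
\begin{equation}\label{whitney}
\theta^2|X|^2\le\int_0^1|S_{[0,1]}|^2\le3|X|\max_{|J|=R_0}|X\cap J|+\sum_{\substack{J\sim J'\\|J|\ge R_0}}\int_0^1|S_JS_{J'}|.
\end{equation}

Fix $J\sim J'$ of length $R$. Let $\omega=(x,x')$ be uniformly distributed on $J\times J'$, and let $\Phi(y,\omega)=u(x,y)+u(x',y)$. If $\nu$ is a balanced difference of order $k$ in $y$, then by Lemmas~\ref{mvt} and~\ref{several},
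$$
|\E\,e^{i\nu\Phi}|\lesssim\big((R/a)^j|\nu|\big)^{-4/(j+1)}.
$$
As $5/(2j)<4/(j+1)\le1$, we see from (\ref{moment}) that
$$
\int_{J\times J'}\left|\int_0^1f(y)e^{i\Phi}\,dy\right|^{2k}dx\,dx'\lesssim R^2(a/R)^{5/2}
$$
whenever $|f|=1$. We choose $f$ so that $fS_JS_{J'}\ge0$. By H\"older's inequality,
$$
\int_0^1|S_JS_{J'}|\lesssim(a^5/R)^{1/(4k)}\big(|X\cap J|\,|X\cap J'|\big)^{1-1/(2k)}.
$$

Each $J$ is related to at most three $J'$, and $\sum_{|J|=R}|X\cap J|^{2-1/k}\le|X|^{2-1/k}$. So the sum in (\ref{whitney}) is $\lesssim(a^5/R_0)^{1/(4k)}|X|^{2-1/k}$. This is at most $\theta^2|X|^2/2$ if $R_0$ is a sufficiently large constant multiple of $\theta^{-8k}a^5|X|^{-4}$, and the result follows from (\ref{whitney}). If this choice of $R_0$ exceeds $1$, we take $J=[0,1]$ instead.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $p=1+k/j$. We will show that
\begin{equation}\label{weak}
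|X_\rho|\lesssim\la^{-1/j}\rho^{-p},\qquad0<\rho\le1.
\end{equation}
Using this for $\rho\ge\la^{-1/(j+k)}$, and $|X_\rho|\le1$ otherwise, we obtain the theorem. We take $M$ as in Theorem~\ref{gen}, except that $M=2$ when $(j,k)=(1,4)$. The constants $0<\ep\le\gamma<1$ will be chosen at the end, and exponents denoted by $C$ depend only on $j$ and $k$.

\emph{Choice of intervals.} Let $r_0$ be the power of two in $(\rho/8,\rho/4]$, and let $x\in X_\rho$. After multiplying by a constant of modulus one, the real part of $T_{[0,y]}(x)$ is a $1$-Lipschitz function of $y$ which is $0$ at $y=0$ and at least $\rho$ at $y=1$. Let $y_1$ be the first multiple of $r_0$ at which it is at least $\rho/4$, and let $y_2=y_1+r_0$. Then $y_2\le1$, and
$$
|T_{[0,y_1]}(x)|\ge\rho/4,\qquad|T_{[y_2,1]}(x)|\ge\rho/4.
$$
We partition $[0,y_1]$ into the maximal dyadic subintervals $D$ with $|D|\le\operatorname{dist}(D,y_2)$. They have length at least $r_0$, and there are $O(1)$ of each length. Hence one of them, say $D_1$, satisfies
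$$
|T_{D_1}(x)|\gtrsim\rho\,(r_0/|D_1|)^{\ep/3}.
$$
In the same way we find $D_2\subset[y_2,1]$, with $|D_2|\le\operatorname{dist}(D_2,y_1)$.

Let $r$ be the power of two with $r\le\operatorname{dist}(D_1,D_2)<2r$, and set $\delta=r_0/r$. Both intervals have length between $r_0$ and $r$, and the average of $e^{iu(x,\cdot)}$ over each has modulus $\gtrsim\delta^2$. We apply Lemma~\ref{broad}, with $\ep/3$ in place of $\ep$, after rescaling each of them to $[0,1]$. This gives an $M$-family in $D_1$ and another in $D_2$, all of whose members $I$ satisfy
$$
|T_I(x)|\ge\tau,\qquad\text{where }\tau=c\rho\delta^\ep
$$
and $c>0$ is a constant. In particular, the members have length between $\tau$ and $r$.

We now fix $r$. Since $\delta$ takes values in $\{1,1/2,1/4,\ldots\}$, it suffices to show that the points $x$ which give rise to this $r$ lie in a set of measure $\lesssim\delta^{c'}\la^{-1/j}\rho^{-p}$, for some $c'>0$.

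\emph{The estimate for fixed intervals.} Suppose that $I_1,\ldots,I_N$ have lengths between $\tau$ and $r$, and satisfy (\ref{kappa}) with $\kappa\le r^k$. Let $X$ be the set where $|T_{I_l}|\ge\tau$ for all $l$, and let $\theta=\tau/\max_l|I_l|$, so that $\theta\gtrsim\delta^2$. When $j\ge3$, we claim that
\begin{equation}\label{jthree}
|X|\lesssim\delta^{-\ep}\theta^{-2N-2}(\la\kappa)^{-1/j}.
\end{equation}
We may suppose that $|X|\ge(\la r^k)^{-1/j}$. Then Lemma~\ref{local}, applied to $I_1$, gives an interval $J$ with $|X\cap J|\ge\theta^2|X|/6$ and $|J|\lesssim\delta^{-C}(\la r^k)^{-1/j}$. In particular $\la\kappa|J|^j\lesssim\delta^{-C}$. Rescaling $J$ to $[0,1]$ and applying (\ref{product}), we get
$$
\theta^{2N}|X\cap J|\lesssim|J|(\la\kappa|J|^j)^{-\sigma/j}\lesssim\delta^{-C(1-\sigma)}(\la\kappa)^{-1/j},
$$
and (\ref{jthree}) follows on taking $\sigma$ close to $1$.

When $j=1$ we argue directly. Let $0<\sigma<1$. We need only the weaker form of (\ref{kappa}) in which the right-hand side is $(\kappa\La)^{-\sigma}$. With $\Phi(x,\omega)=\sum_lu(x,y_l)$ as before, and a suitable $g$ of modulus one,
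$$
\theta^{2N}|X|^2\le\E\left|\int_Xge^{i\Phi}\,dx\right|^2\lesssim\int_X\int_X\frac{dx\,dx'}{(\la\kappa|x-x'|)^{\sigma}}\lesssim\frac{|X|^{2-\sigma}}{(\la\kappa)^{\sigma}},
$$
so that
\begin{equation}\label{jone}
|X|\lesssim\theta^{-2N/\sigma}(\la\kappa)^{-1}.
\end{equation}

\emph{Long intervals.} Consider first those $x$ for which one of the two families has a parent of length $\ell\ge\rho\delta^{-\gamma}$. We use the members of that family, with $\kappa=\ell^k$. The corresponding set has measure
$$
\lesssim\delta^{-\ep}(\ell/\tau)^A(\la\ell^k)^{-1/j}
$$
for some $A<p$ depending only on $j$ and $k$. Indeed, when $j\ge3$ we take $A=2M+2$ by (\ref{jthree}), and $\sqrt k\ge2j+2$ implies that $A<2\sqrt k+5\le p$. When $j=1$ and $k\ge6$ we have $2M\le k$, and we take $A=2M+1/2$ by (\ref{jone}). When $(j,k)=(1,4)$ we use (\ref{jone}) with $N=2$ and $\sigma=\sigma(4,2)=5/6$, so that $A=24/5$.

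There are $O(1/\ell)$ families for each $\ell$. Summing over powers of two, the total measure is
$$
\lesssim\delta^{-\ep}\tau^{-A}\la^{-1/j}\sum_{\ell\ge\rho\delta^{-\gamma}}\ell^{A-p}\lesssim\delta^{\gamma(p-A)-C\ep}\la^{-1/j}\rho^{-p}.
$$

\emph{Short intervals.} For the remaining $x$ we take one member from each family, say $I$ and $I'$. They have lengths between $\tau$ and $\rho\delta^{-\gamma}$, are at distance at least $r$, and lie in an interval of length at most $4r$. There are $O(r/\tau^2)$ such pairs of dyadic intervals. By Lemma~\ref{several}, if $|U^{(k)}|\ge\La$, then
$$
\left|\frac1{|I|}\int_Ie^{iU}\right|\left|\frac1{|I'|}\int_{I'}e^{iU}\right|\lesssim(r/\tau)^2(\La r^k)^{-4/(k+1)}=(\kappa\La)^{-4/(k+1)},
$$
where $\kappa=r^k(\tau/r)^{(k+1)/2}$. The left-hand side is also at most $1$, so (\ref{kappa}) holds for the list in which each of $I$ and $I'$ is repeated $k$ times. Here $\theta\gtrsim\delta^{2\gamma}$. By (\ref{jthree}), or by (\ref{jone}) with $\sigma=1/2$, the total measure is
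$$
\lesssim\delta^{-C\gamma}\,r\tau^{-2}(\la\kappa)^{-1/j}\lesssim\delta^{(k-2j-1)/(2j)-C\gamma}\la^{-1/j}\rho^{-p}.
$$

In all cases $k>2j+1$. We choose $\gamma$ so small that this last power of $\delta$ is positive, and then $\ep$ so small that $\gamma(p-A)-C\ep>0$. This proves (\ref{weak}).
\end{proof}

The corresponding sublevel set estimate follows in the usual way. For $j\le k$, it was proved in \cite{ca} with the exponent $1/(j(k+1))$, and with a logarithmic factor when $j=1$.

\begin{cor}
Under the hypotheses of Theorem~\ref{main}, for all $\alpha>0$,
$$
|\{(x,y)\in[0,1]^2:|u(x,y)|\le\alpha\}|\le C_{j,k}(\alpha/\la)^{1/(j+k)}.
$$
\end{cor}

\begin{proof}
Let $\psi$ be a non-negative Schwartz function with $\psi\ge1$ on $[-1,1]$. By Fourier inversion and Theorem~\ref{main}, the measure is at most
$$
\int_{[0,1]^2}\psi(u/\alpha)\lesssim\int_{\mathbb{R}}|\hat\psi(s)|\,(|s|\la/\alpha)^{-1/(j+k)}\,ds\lesssim(\alpha/\la)^{1/(j+k)}.\qedhere
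$$
\end{proof}

We have not found the best exponent for every oscillatory integral in the plane. When $\beta=(1,2)$, Theorem~\ref{gen} does not improve on the exponent $1/4$ of \cite{ca}, while the example gives $1/3$. When $j$ and $k$ are comparable, it gives an exponent of order $k^{-3/2}$, while the example gives order $k^{-1}$. For $\beta=(1,3)$, for $\beta=(1,5)$, and for $\beta=(2,k)$ with $k\ge18$, the exponent is sharp, but we have not removed the factor $\la^\ep$.

\end{document}
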